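\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\boldsymbol E}
\newcommand{\bP}{\boldsymbol P}
\newcommand{\bU}{\boldsymbol U}
\newcommand{\eN}{\mathcal N}
\newcommand{\eH}{\mathcal H}
\newcommand{\bom}{\boldsymbol\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nodal domains in large dimensions]{Nodal domains of random smooth functions in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Nazarov and Sodin, a Gaussian spherical harmonic of large degree $n$ on $S^m$ has about $a(m)n^m$ nodal domains. We prove that $a(m)$ is doubly exponentially small in $m$, and that its size is dictated by Pleijel's constant $\gamma_m=(2/e)^{m+o(m)}$: we have $\log(1/a(m))=m^{O(1)}/\gamma_m$. Moreover, in large dimensions a random spherical harmonic has exactly two nodal domains until $\log n$ reaches $m^{O(1)}/\gamma_m$, and at least $n^{m-1}$ afterwards. For random combinations of all the eigenfunctions below a given eigenvalue on a compact manifold, the corresponding constant $b(m)$ is far larger: $\log b(m)\sim-\frac14m^2\log m$.
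\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed connected Riemannian manifold $(M,g)$ of dimension $m\ge2$. For a smooth function $u$ on $M$ let $\eN(u)$ be the number of its \emph{nodal domains}, that is, of connected components of $\{u\ne0\}$. We consider two classical ways of choosing $u$ at random.

In the first, $M=S^m$ and $u=F_{m,n}$ is a standard Gaussian vector, for the $L^2$ inner product, in the space of spherical harmonics of degree $n$. In the second, $M$ is arbitrary and $u=u_L$ is a standard Gaussian vector in the span $\bU_L$ of the Laplace eigenfunctions with eigenvalues $\le L$. By the work of Nazarov and Sodin \cite{NS1,NS2}, see also \cite{SW}, the limits
\[
a(m):=\lim_{n\to\infty}\frac{\bE\,\eN(F_{m,n})}{n^m},\qquad
b(m):=\lim_{L\to\infty}\frac{\bE\,\eN(u_L)}{\dim\bU_L}
\]
exist and are positive, and $b(m)$ does not depend on $(M,g)$. Up to an explicit normalization, $a(m)$ also counts the nodal domains of monochromatic random waves on $\bR^m$ and on every compact $m$-manifold \cite{SW}.

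Nicolaescu \cite{N} settled the parallel question for critical points. He showed that $u_L$ has on average $\sim C(m)\dim\bU_L$ of them, that $\log C(m)\sim\frac m2\log m$, and he used his formula to bound $a(2)$ from above. The nodal count is not a local quantity, and no formula is known for $a(m)$ or $b(m)$. In this paper we find their size for large $m$.

Let $j$ be the first positive zero of the Bessel function $J_{m/2-1}$, and $\bom_m$ the volume of the unit ball of $\bR^m$. \emph{Pleijel's constant} is
\begin{equation}\label{eq:gamma}
\gamma_m:=\frac{(2\pi)^m}{\bom_m^2\,j^m}=\Gamma\Bigl(1+\frac m2\Bigr)^2\Bigl(\frac2j\Bigr)^m .
\end{equation}
It arises in a deterministic problem: the $k$-th eigenfunction of a compact $m$-manifold has at most $(\gamma_m+o(1))k$ nodal domains \cite{BM,Pl}.

\begin{theorem}\label{th:1}
There is an absolute constant $C$ such that, for all large $m$,
\[
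\exp\bigl(-m^{C}/\gamma_m\bigr)\le a(m)\le\exp\bigl(-m^{-C}/\gamma_m\bigr).
\]
In particular, if $\alpha_1=-2.338\ldots$ is the first zero of the Airy function, then
\begin{equation}\label{eq:loglog}
\log\log\frac1{a(m)}=m\log\frac e2+2^{1/3}|\alpha_1|\,m^{1/3}+O(\log m).
\end{equation}
\end{theorem}

Our estimates are uniform in the degree, so they also locate the moment at which the Nazarov--Sodin law sets in.

\begin{theorem}\label{th:2}
There is an absolute constant $C$ with the following property. Let $n=n(m)\ge1$ and let $m\to\infty$.
\begin{enumerate}
\item[(a)] If $\log n\le m^{-C}/\gamma_m$, then with probability tending to $1$ the function $F_{m,n}$ has exactly two nodal domains.
\item[(b)] If $\log n\ge m^{C}/\gamma_m$, then with probability tending to $1$ it has at least $n^{m-1}$ nodal domains.
\end{enumerate}
\end{theorem}

On $S^2$, harmonics of high degree with two nodal domains exist \cite{Lew} but are exceptional \cite{NS1}. By Theorem \ref{th:2}, in large dimensions they are the rule up to the degree $\exp\bigl((e/2+o(1))^m\bigr)$. The ensemble $\bU_L$ behaves quite differently.

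\begin{theorem}\label{th:3}
As $m\to\infty$, $\ \log b(m)=-\frac14m^2\log m+O(m^2\log\log m)$.
\end{theorem}

The earlier upper bounds that we know of count critical points by the Kac--Rice formula \cite{FLL,GW2,N}. Those of Gayet and Welschinger \cite{GW2} are governed by the probability that a Gaussian symmetric matrix is definite, and have the form $\exp(-cm^2)$. Lower bounds come from the barrier method of \cite{NS1}; see \cite{IR,LL}. For $b(m)$, Gayet and Welschinger \cite{GW1} obtained a lower bound of the form $\exp(-\exp(Cm^{3/2}))$. Thus it was not known whether these constants decay like a single or a double exponential. Our theorems show that both happen, one for each ensemble.

The reason for the difference is that a function in $\bU_L$ can have a tiny nodal domain, created by an unlikely $2$-jet at one point. An eigenfunction cannot. If its eigenvalue is $1$, then by the Faber--Krahn inequality each nodal domain has volume at least about $\bom_mj^m$. A region of this volume carries about $1/\gamma_m$ degrees of freedom, and we show that a third nodal domain costs that many.

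The main work is the upper bound in Theorem \ref{th:1}. Call a harmonic \emph{tame} on a ball if its first few derivatives have their typical size everywhere on it. For a tame harmonic we prove that most long geodesics issuing from \emph{any} point where it is not too close to zero, and positive, can be pushed into the positive set by a displacement of length $O(\log m)$. This uses the mean value property and concentration of measure on spheres. By the Gaussian isoperimetric inequality, outside an event of probability about $e^{-\tau^2/2}$ our random harmonic is $u+h$ with $u$ tame and $\|h\|\le\tau$. If $\tau^2\le m^{-C}/\gamma_m$, then $h$ is negligible outside a set much smaller than the Faber--Krahn volume. Such a set blocks too few geodesics to cut off a nodal domain.

Several tools are borrowed. Gaussian isoperimetry and the barrier were introduced in this subject by Nazarov and Sodin \cite{NS1}. We localize the Faber--Krahn inequality as Lieb did \cite{Li}, and our count of blocked geodesics is a form of the segment inequality of Cheeger and Colding \cite{CC}. Lemma \ref{lem:L2} is a dimension-free version, for the sphere, of an estimate of Sogge \cite{So}. The use of random matrices to describe Hessians in large dimensions goes back to Fyodorov \cite{Fy}; see also \cite{ABC,N}. We do not determine the power of $m$ in Theorem \ref{th:1}, and we obtain no numerical information in small dimensions.

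Section \ref{s:2} collects estimates on spherical harmonics that are uniform in the degree and the dimension. Theorems \ref{th:1} and \ref{th:2} are proved in Section \ref{s:3}, and Theorem \ref{th:3} in Section \ref{s:4}. Appendix \ref{s:A} states the standard results that we use, and Appendix \ref{s:B} contains the estimates on random matrices.

\section*{Notations}

\begin{enumerate}
\item The letters $C,c$ denote positive absolute constants that may change from line to line, while $C_0,C_1,c_0$ are fixed ones. The dimension $m$ is larger than an absolute constant, and $o(1)$ refers to $m\to\infty$, uniformly in $n$.
\item $B(x,s)$ and $S(x,s)$ are the closed geodesic ball and the geodesic sphere of center $x$ and radius $s$.
\item For a tensor $T$, $|T|$ is its norm as a multilinear form and $|T|_{HS}$ its Hilbert--Schmidt norm.
\item For a symmetric $m\times m$ matrix $X$ we set $X^\circ:=X-\frac{\tr X}mI$, and $\|X\|_1$ is the sum of the moduli of its eigenvalues.
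\item $A$ is a random symmetric $m\times m$ matrix with density proportional to $e^{-\tr A^2/4}$.
\end{enumerate}

\section{Spherical harmonics in large dimensions}\label{s:2}

\subsection{The covariance kernel}
Fix $n\ge2$, set $\lambda:=\sqrt{n(n+m-1)}$, and let $\Sigma\subset\bR^{m+1}$ be the sphere of radius $\lambda$. We view the space $\eH$ of harmonics of degree $n$ as a space of functions on $\Sigma$, so that $\tr\nabla^2u=-u$ for $u\in\eH$. Put
\[
d:=\dim\eH,\qquad \|u\|^2:=\frac d{\vol\Sigma}\int_\Sigma u^2,
\]
and let $F$ be a standard Gaussian vector for this norm. Up to scaling, $F$ is $F_{m,n}$.

We recall some classical facts \cite{Mu}. We have $\bE F(x)F(y)=G(\dist(x,y))$, where
\begin{equation}\label{eq:laplace}
G(t)=\bE\Bigl(\cos\frac t\lambda+iw\sin\frac t\lambda\Bigr)^n
\end{equation}
and $w$ is the first coordinate of a uniform point of $S^{m-1}$. Every $u\in\eH$ satisfies $|u|\le\|u\|$, and its mean over $S(x,s)$ is $u(x)G(s)$. The mean of $G(\dist(x,\cdot))^2$ over $\Sigma$ is $1/d$.

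Expanding the logarithm in \eqref{eq:laplace} gives, for $n\ge m^{10}$ and $0\le t\le m$,
\begin{equation}\label{eq:bessel}
|G(t)-\Lambda(t)|\le\frac{Cm^2}n,\qquad
\Lambda(t):=\bE e^{itw}=\Gamma\Bigl(\frac m2\Bigr)\Bigl(\frac2t\Bigr)^{\frac m2-1}J_{\frac m2-1}(t).
\end{equation}
The product formula for Bessel functions reads $\Lambda(t)=\prod_k(1-t^2/j_k^2)$, where $j_1=j$ and $\sum_kj_k^{-2}=1/(2m)$. Hence $0\le\Lambda(t)\le e^{-t^2/2m}$ on $[0,j]$. Set $s_0:=2\sqrt{m\log m}$. For $n\ge m^{10}$ we get
\begin{equation}\label{eq:G}
G\ge\tfrac12\ \text{on }[0,1],\qquad G\ge-m^{-2}\ \text{on }[0,s_0],\qquad |G(s_0)|\le2m^{-2}.
\end{equation}

\subsection{Tame harmonics}
Set $K_p:=C_0\,m^{(1-p)/2}\sqrt{\log m}$.

\begin{definition}
A function $u\in\eH$ is \emph{tame} on a ball $B\subset\Sigma$ if, at every point of $B$, we have $|\nabla^pu|\le K_p/2$ for $0\le p\le3$, and $(\nabla^2u)^\circ$ has at least $c_0m$ eigenvalues $\ge1/(4\sqrt m)$.
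\end{definition}

\begin{lemma}\label{lem:tame}
The constants $C_0,c_0$ can be chosen so that, for every $n\ge2$ and every ball $B$ of radius at most $m^{11}$, the function $F$ is tame on $B$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
For complex $t$ with $|t|\le\sqrt m$, the number $\theta=t/\lambda$ satisfies $|\theta|\le1$, and $|\cos\theta+iw\sin\theta|\le\exp(|\theta|^2+2|w\theta|)$. Since $n\le\lambda$ and $nm\le\lambda^2$, we get $|G(t)|\le e\,\bE e^{2\sqrt m|w|}\le C$. Let $v\in T_x\Sigma$ be a unit vector and $p\le3$. By Cauchy's estimate, the variable $X_p(x,v):=\nabla^pF(x)(v,\dots,v)$ has variance $|G^{(2p)}(0)|\le Cm^{-p}$.

Next we check that $(x,v)\mapsto X_p(x,v)\in L^2(\bP)$ is $C$-Lipschitz. Equivalently, $\nabla^ph(x)(v,\dots,v)$ is $C$-Lipschitz whenever $\|h\|\le1$. On a great circle $h$ is a trigonometric polynomial of degree $\le n\le\lambda$, bounded by $1$. By Bernstein's inequality $|\nabla^ph(x)(v,\dots,v)|\le1$. This is a polynomial of degree $p$ in $v$, so it is $C$-Lipschitz in $v$. Parallel transport along a geodesic of length $s$ is induced by a plane rotation of angle $s/\lambda$. A second use of Bernstein's inequality shows that it changes our quantity by at most $s$.

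The unit tangent bundle over $B$ is covered by $(m^C/\varepsilon)^{2m}$ balls of radius $\varepsilon<1$. By (A1), with probability $1-o(1)$,
\[
\sup|X_p|\le Cm^{-p/2}\sqrt{m\log m},\qquad0\le p\le3 .
\]
For $p\le2$ the tensor $\nabla^pF$ is symmetric. The tensor $\nabla^3F$ differs from its symmetrization by at most $C|\nabla F|/\lambda^2\le C|\nabla F|/m$. Polarization now gives the bounds on $|\nabla^pF|$.

The law of $(\nabla^2F(x))^\circ$ is Gaussian and $O(m)$-invariant, so it is the law of $\sigma A^\circ$ for some $\sigma\ge0$. By Bochner's formula and $\lambda^2\ge2(m+1)$,
\[
\sigma^2(m^2+m-2)=\bE|(\nabla^2F)^\circ|_{HS}^2=1-\frac{m-1}{\lambda^2}-\frac1m\ge\frac13 .
\]
Hence $\sigma\ge1/(2m)$. By \eqref{eq:B1}, at a given point $(\nabla^2F)^\circ$ has $c_0m$ eigenvalues $\ge1/(2\sqrt m)$, except with probability $e^{-cm^2}$. So with probability $1-o(1)$ this holds at all the points of a $\frac1m$-net of $B$ of cardinality $m^{Cm}$. The bound on $\nabla^3F$ extends it to $B$, with $1/(4\sqrt m)$ in place of $1/(2\sqrt m)$.
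\end{proof}

\subsection{The range of influence of a perturbation}

\begin{lemma}\label{lem:L2}
If $h$ is a spherical harmonic of any degree on the unit sphere $S^m$ and $0<\rho\le\pi/4$, then
\[
\int_{B(x,\rho)}h^2\le C\rho\int_{S^m}h^2 .
\]
\end{lemma}

\begin{proof}
Separate variables in polar coordinates centered at $x$, and multiply each radial factor by $(\sin\theta)^{(m-1)/2}$. By orthogonality it suffices to show that $\int_0^\rho\varphi^2\le C\rho\int_0^\pi\varphi^2$ when
\[
\varphi''+Q\varphi=0,\qquad Q=N^2-\frac{\beta(\beta-1)}{\sin^2\theta},\qquad\beta\ge\frac{m-1}2,
\]
and $\varphi$ vanishes to order $\beta$ at $0$ and $\pi$. Here $N=\deg h+\frac{m-1}2$.

The function $E=\varphi'^2+Q\varphi^2$ vanishes at $0$, and $E'=Q'\varphi^2\ge0$ on $(0,\pi/2)$. On the part of $(0,\rho)$ where $Q\ge N^2/2$ we have $\varphi^2\le2E(\rho)/N^2$. On the rest, $Q'\ge N^2\cot\rho$, so $\varphi^2\le E'\tan\rho/N^2$. Therefore $\int_0^\rho\varphi^2\le C\rho E(\rho)/N^2$. Since $\int_0^\pi\varphi'^2=\int_0^\pi Q\varphi^2$, we also have
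\[
E(\rho)\le\frac4\pi\int_{\pi/4}^{\pi/2}E\le\frac8\pi N^2\int_0^\pi\varphi^2.\qedhere
\]
\end{proof}

For $h\in\eH$ and $s\ge0$, let $Z_s(h)$ be the set of points at distance at most $s$ from
\[
\Bigl\{y\in\Sigma;\ \max_{0\le p\le3}|\nabla^ph(y)|\ge m^{-2}\Bigr\}.
\]

\begin{lemma}\label{lem:Z}
If $n\ge m^{10}$ and $B$ is a ball of radius $2m^4$, then
\[
\vol\bigl(Z_s(h)\cap B\bigr)\le Cm^8e^{3s}\,\frac{(2\pi)^m}{\bom_m}\,\|h\|^2 .
\]
\end{lemma}

\begin{proof}
Let $H$ be the homogeneous harmonic polynomial extending $h$, and let $D$ be the derivative in $\bR^{m+1}$. A homogeneous harmonic polynomial $P$ of degree $k\le n$ satisfies
\[
\int_\Sigma|DP|^2=\frac{k(2k+m-1)}{\lambda^2}\int_\Sigma P^2\le2\int_\Sigma P^2 .
\]
The entries of $D^kH$ are again homogeneous harmonic polynomials. By induction and Lemma \ref{lem:L2},
\[
\int_B|D^kH|_{HS}^2\le C2^k\,\frac{m^4}\lambda\int_\Sigma h^2 .
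\]
For $p\le3$ we have $|\nabla^ph|\le C\sum_{q\le3}|D^qH|$, because $\lambda\ge1$. So Taylor's formula shows that, at every $x\in Z_s(h)$,
\[
m^{-2}\le C\sum_{q\le3}\sum_{k\ge0}\frac{s^k}{k!}\,|D^{k+q}H(x)|_{HS}.
\]
The square of the $L^2(B)$ norm of the right-hand side is at most $Ce^{3s}m^4\lambda^{-1}\int_\Sigma h^2$. Finally, $d\ge n^{m-1}/(m-1)!$ and $m!\,\bom_m\vol(S^m)=2(2\pi)^m$, so
\[
\frac1\lambda\int_\Sigma h^2=\frac{\lambda^{m-1}\vol(S^m)}d\|h\|^2\le C\,\frac{(2\pi)^m}{\bom_m}\|h\|^2 .
\]
Chebyshev's inequality completes the proof.
\end{proof}

\section{The proof of Theorems \ref{th:1} and \ref{th:2}}\label{s:3}

Until Subsection \ref{ss:end} we assume that $n\ge m^{10}$. We fix $x_0\in\Sigma$ and set
\[
R:=m^2,\qquad R':=m^4,\qquad B:=B(x_0,2R'),\qquad\ell:=C_1\log m .
\]
The constant $C_1$ is chosen in Lemma \ref{lem:sphere}. A \emph{ray} from $y$ is a geodesic segment of length $R'$ starting at $y$. Proportions of rays refer to the uniform measure on their initial directions.

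\subsection{Pushing paths into the positive set}
For $u\in\eH$ define
\[
\Theta_u:=u+\frac12\min\Bigl(\ell|\nabla u|,\ \frac{|\nabla u|^2}{K_2}\Bigr).
\]
This is the value that $u$ is sure to reach after one short step along its gradient.

\begin{lemma}\label{lem:push}
Let $\Gamma$ be a path from $x$ to $y$, with $u(x),u(y)>0$. Suppose that $\Theta_u>0$ on $\Gamma$, and that $|\nabla^2u|\le K_2$ within distance $\ell$ of $\Gamma$. Then $x$ and $y$ lie in the same nodal domain of $u$.
\end{lemma}

\begin{proof}
Let $\eta:=\min(\ell/|\nabla u|,1/K_2)$. The vector field $\eta\nabla u$ is continuous and has length at most $\ell$. For $z\in\Gamma$ and $0\le t\le1$, Taylor's formula gives
\[
u\bigl(\exp_z(t\eta\nabla u)\bigr)\ge u(z)+\tfrac t2\,\eta|\nabla u(z)|^2 .
\]
At $t=1$ the right-hand side is $\Theta_u(z)$. So $z\mapsto\exp_z(\eta\nabla u)$ maps $\Gamma$ to a path in $\{u>0\}$. The same inequality joins its ends to $x$ and $y$ within $\{u>0\}$.
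\end{proof}

\begin{lemma}\label{lem:sphere}
Let $u$ be tame on $B$, and let $B(z,s)\subset B$ with $0<s\le s_0$. Let $S$ be the sphere $S(z,s)$ or an equator of it. Denote by $\bar u$ the mean of $u$ over $S$, and by $g^2$ the mean of $|\nabla u|^2$. Then
\begin{equation}\label{eq:g}
g\ge c\,\frac{\min(s,m^{1/4})}{\sqrt m}.
\end{equation}
If $C_1$ is large enough then, outside a subset of $S$ of relative measure at most $2m^{-9}$,
\begin{equation}\label{eq:theta}
\Theta_u\ge\bar u+\frac1{16}\min\Bigl(\ell g,\ \frac{g^2}{K_2}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $r:=\min(s,m^{1/4})$. Choose $y$ uniformly on $S$, and then $y'$ uniformly among the points of $S$ at distance $r$ from $y$. Then $y'$ is also uniform on $S$. Given $y$, the geodesic from $y$ to $y'$ has initial direction $v=\alpha e+e'$. Here $\alpha\ge\frac12$ is a constant, $e$ is a uniform unit vector tangent to $S$, and $e'$ is a fixed vector normal to $S$.

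Let $X=\nabla^2u(y)$. Tameness gives $|X|_{HS}^2\ge|X^\circ|_{HS}^2\ge c_0/16$, and $S$ has codimension at most $2$. So, given $y$,
\[
\bE|Xv|^2\ge\alpha^2\,\bE|Xe|^2\ge\frac{|X|_{HS}^2-2K_2^2}{4m}\ge\frac cm .
\]
By Taylor's formula, $|\nabla u(y)|+|\nabla u(y')|\ge r|Xv|-K_3r^2$. Taking $L^2$ norms gives $2g\ge cr/\sqrt m-K_3r^2$. This proves \eqref{eq:g}, because $K_3r=o(1/\sqrt m)$. It follows that
\begin{equation}\label{eq:small}
K_2\,s\sqrt{\frac{\log m}m}=C_0\,\frac{s\log m}m=o(g),\qquad\text{uniformly for }0<s\le s_0 .
\end{equation}

Apply (A4) on $S$ with $p=\log m$, first to the $K_2$-Lipschitz function $\varphi=|\nabla u|$. By \eqref{eq:small}, $\|\varphi-\bar\varphi\|_p=o(g)$. Hence $\bar\varphi=(1-o(1))g$ and $\|\varphi\|_p\le2g$. Now (A4) applied to $u$ gives $\|u-\bar u\|_p\le Cgs\sqrt{\log m/m}$. By Markov's inequality, a function exceeds $e^9$ times its $L^p$ norm on a set of relative measure at most $m^{-9}$. So outside a set of relative measure $2m^{-9}$,
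\[
|\nabla u|\ge\frac g2,\qquad u\ge\bar u-Cgs\sqrt{\frac{\log m}m}.
\]
The first inequality gives $\Theta_u\ge u+\frac18\min(\ell g,g^2/K_2)$. The error in the second is at most $2Cg\log m$, which is at most $\ell g/16$ if $C_1$ is large. By \eqref{eq:small} it is also at most $g^2/(16K_2)$. This proves \eqref{eq:theta}.
\end{proof}

\begin{proposition}\label{prop:rays}
Let $u$ be tame on $B$, and let $y\in B(x_0,4R)$ satisfy $u(y)\ge1/(2m)$. Then $\Theta_u\ge1/(5m)$ along a proportion $1-o(1)$ of the rays from $y$.
\end{proposition}

\begin{proof}
We claim that, for each $s\in(0,R']$, we have $\Theta_u\ge1/(4m)$ on $S(y,s)$ outside a set of relative measure $2m^{-9}$. This suffices. Indeed, $\Theta_u$ is $m$-Lipschitz on $B$, so we only have to apply the claim to the $m^7$ positive multiples of $m^{-3}$ in $(0,R']$.

\emph{The case $s\le s_0$.} Apply Lemma \ref{lem:sphere} to $S(y,s)$, where $\bar u=u(y)G(s)$. If $s\le1$, then $\bar u\ge1/(4m)$ by \eqref{eq:G}. If $1\le s\le s_0$, then $\bar u\ge-K_0m^{-2}\ge-1/m$. In that range $g\ge c/\sqrt m$, so the last term of \eqref{eq:theta} is at least $c/\sqrt{m\log m}\ge2/m$.

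\emph{The case $s>s_0$.} The sphere $S(y,s)$ contains a round $(m-2)$-sphere $S$ with the same Euclidean radius as the geodesic spheres of radius $s_0$. The uniform measure on $S(y,s)$ is the average of the uniform measures on the images of $S$ under the rotations fixing $y$. It is therefore enough to prove the claim for each such $S$.

The sphere $S$ is an equator of some $S(z,s_0)$, and $B(z,s_0)\subset B$. By \eqref{eq:g} we have $g\ge cm^{-1/4}$ on $S$, so the minimum in \eqref{eq:theta} equals $\ell g$. It remains to estimate the mean $\bar u$ of $u$ over $S$.

Let $\xi$ be uniform on $S(z,s_0)$ and let $\xi'$ be the nearest point of $S$. Then $\xi'$ is uniform on $S$, and $r:=\dist(\xi,\xi')$ satisfies $\bE r^2\le Cs_0^2/m\le C\log m$. Since $|u(\xi)-u(\xi')|\le r|\nabla u(\xi')|+K_2r^2$, we get
\[
|\bar u-u(z)G(s_0)|\le Cg\sqrt{\log m}+CK_2\log m\le Cg\sqrt{\log m}.
\]
By \eqref{eq:G}, $|u(z)G(s_0)|\le1/m$. So the right-hand side of \eqref{eq:theta} is at least
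\[
-\frac1m-Cg\sqrt{\log m}+\frac{C_1}{16}\,g\log m\ge\frac1m.\qedhere
\]
\end{proof}

\subsection{Local uniqueness of the positive domain}

\begin{lemma}\label{lem:FK}
There is a number $V=c\,\bom_mj^m$ with the following property. For every nodal domain $\Omega$ of a nonzero $u\in\eH$ there is $y\in\Sigma$ such that $\vol(\Omega\cap B(y,R))\ge V$.
\end{lemma}

\begin{proof}
Let $\varphi=u\mathbf 1_\Omega$ and $\chi_y=(1-\dist(y,\cdot)/R)_+$. Integration by parts gives
\[
\int|\nabla(\chi_y\varphi)|^2=\int\chi_y^2\varphi^2+\int|\nabla\chi_y|^2\varphi^2 .
\]
Fix $x$ and let $v$ be the volume of a ball of radius $R$. Then $\int|\nabla\chi_y(x)|^2dy=v/R^2$. Also $\int\chi_y(x)^2dy\ge cv/m^2$, since $\chi_y(x)\ge1/m$ when $\dist(x,y)\le(1-\frac1m)R$. Integrating in $y$, we find a point $y$ for which $\chi_y\varphi\ne0$ has Rayleigh quotient at most $1+Cm^2/R^2=1+C/m^2$.

In normal coordinates on $B(y,R)$, the metric and the volume density are Euclidean up to factors $1+O(mR^2/\lambda^2)$. So in these coordinates $\Omega\cap B(y,R)$ has first Euclidean Dirichlet eigenvalue at most $1+C/m^2$. By the Faber--Krahn inequality its volume is at least $c\,\bom_mj^m$.
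\end{proof}

\begin{definition}
The point $x_0$ is \emph{good} for $F$ if
\begin{enumerate}
\item[(i)] $\vol(\{F>0\}\cap B(x_0,R))\ge2V$, and
\item[(ii)] one nodal domain $\Omega(x_0)$ contains all of $\{F>0\}\cap B(x_0,3R)$ apart from a set of volume less than $V$.
\end{enumerate}
Otherwise it is \emph{bad}.
\end{definition}

\begin{proposition}\label{prop:good}
The probability that $x_0$ is bad is at most $\exp(-m^{-C}/\gamma_m)$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the closed set of those $u\in\eH$ that are tame on $B$ and satisfy $u\ge1$ on at least $1/20$ of the volume of $B(x_0,R)$. The expected proportion of this ball on which $F\ge1$ exceeds $0.15$. So the last condition has probability at least $0.1$, and Lemma \ref{lem:tame} gives $\bP(F\in\mathcal T)\ge1/20$. By (A2), outside an event of probability $e^{-(\tau-2)^2/2}$ we can write
\[
F=u+h,\qquad u\in\mathcal T,\qquad\|h\|\le\tau .
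\]
Write $Z_s=Z_s(h)$. Note that $e^{3\ell}=m^{3C_1}$ and $(2\pi)^m/\bom_m=\gamma_m\bom_mj^m$. By Lemma \ref{lem:Z} we may take $\tau^2=m^{-C}/\gamma_m$, with $C$ large, and ensure that
\begin{equation}\label{eq:Zsmall}
10(R'+1)\vol(Z_{\ell+2}\cap B)<V .
\end{equation}
Since $1/\gamma_m$ grows exponentially, it suffices to show that $x_0$ is good for every such $F$.

We have $F>0$ on $\{u\ge1\}\setminus Z_0$, and the volume of $B(x_0,R)$ exceeds $60V$. This gives (i). We prove (ii) in three steps.

\smallskip\noindent\emph{Step 1. Few points are blocked.}
Let $W$ be the set of $x\in B(x_0,3R)$ such that at least one tenth of the rays from $x$ meet $Z_{\ell+1}$. Such a ray, prolonged by one unit, spends at least one unit of time in $Z_{\ell+2}\cap B$. The geodesic flow preserves the Liouville measure, so
\[
\tfrac1{10}\vol W\le(R'+1)\vol(Z_{\ell+2}\cap B).
\]
By \eqref{eq:Zsmall}, $\vol W<V$. We will show that all the points of $\{F>0\}\cap B(x_0,3R)$ outside $W$ lie in one nodal domain.

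\smallskip\noindent\emph{Step 2. Leaving the nodal set.}
Let $x$ be such a point. Then $x\notin Z_{\ell+1}$. We claim that the nodal domain of $x$ contains a point $x'$ with $\dist(x,x')\le1$ and $F(x')\ge1/m$.

We may assume that $F(x)<1/m$. The Hessian $\nabla^2F(x)=(\nabla^2F)^\circ-\frac FmI$ then has a unit eigenvector $v$ with eigenvalue at least $1/(5\sqrt m)$. Choose its sign so that $\nabla F\cdot v\ge0$. As $|\nabla^3F|\le K_3$ on $B(x,1)$, we get
\[
F(\exp_xsv)\ge F(x)+\frac{s^2}{20\sqrt m},\qquad0\le s\le1 .
\]
So we can take $x'=\exp_xv$.

\smallskip\noindent\emph{Step 3. Joining two points.}
The plane rotation taking $x$ to $x'$ moves every point of $\Sigma$ by at most $1$. Hence fewer than one tenth of the rays from $x'$ meet $Z_\ell$. Also $u(x')\ge1/(2m)$. By Proposition \ref{prop:rays}, at least $4/5$ of the rays from $x'$ avoid $Z_\ell$ and satisfy $\Theta_u\ge1/(5m)$ throughout. Along these rays
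\[
|\Theta_F-\Theta_u|\le(1+\ell)m^{-2}<\frac1{5m},
\]
and within distance $\ell$ of them $|\nabla^2F|\le K_2$. They fill at least $4/5$ of the volume of $B(x',R')$.

Let $y$ be a second point as in Step 2, and $y'$ the associated point. The balls $B(x',R')$ and $B(y',R')$ share a proportion $1-O(mR/R')=1-o(1)$ of their volume. So one of the rays just selected from $x'$ meets one of those selected from $y'$. This gives a path from $x'$ to $y'$ that satisfies the hypotheses of Lemma \ref{lem:push} for $F$. Hence $x'$ and $y'$, and with them $x$ and $y$, lie in the same nodal domain.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
For $n\ge m^{10}$ we have $\bE\,\eN(F)\le2+n^m\exp(-m^{-C}/\gamma_m)$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be a maximal $R$-separated subset of $\Sigma$. It has at most $n^m$ points. Join two of them when their distance is at most $2R$. The resulting graph is connected and its degrees are at most $C^m$. Let $\mathcal B$ be the number of bad points of $\mathcal P$.

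If $x$ and $x'$ are adjacent good points, then $\Omega(x)$ has volume greater than $V$ in $B(x,R)\subset B(x',3R)$. Hence $\Omega(x)=\Omega(x')$. The subgraph of good points has at most $1+C^m\mathcal B$ components, so there are at most that many distinct domains $\Omega(x)$.

By Lemma \ref{lem:FK}, every positive nodal domain has volume at least $V$ in $B(x,2R)$ for some $x\in\mathcal P$. If $x$ is good, this domain is $\Omega(x)$. A bad $x$ accounts for at most $\bom_m(2R)^m/V\le(Cm)^m$ domains. So $F$ has at most $1+(Cm)^m\mathcal B$ positive nodal domains.

Take expectations, use Proposition \ref{prop:good} and the symmetry $F\mapsto-F$, and absorb the factor $(Cm)^m$ by increasing $C$.
\end{proof}

\subsection{The lower bound}
Set $\nu=\frac m2-1$. The Airy asymptotics of Bessel functions \cite[\S\S10.19, 10.21]{DLMF} give
\begin{equation}\label{eq:airy}
j=\nu+|\alpha_1|\Bigl(\frac\nu2\Bigr)^{1/3}+O(1),\qquad J_\nu'\le-c\,\nu^{-2/3}\ \text{ on }[j,j+1].
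\end{equation}
Together with \eqref{eq:gamma} and Stirling's formula, the first relation yields
\begin{equation}\label{eq:gammaasy}
\log(1/\gamma_m)=m\log\frac e2+2^{1/3}|\alpha_1|m^{1/3}+O(\log m).
\end{equation}

\begin{proposition}\label{prop:lower}
Let $n\ge e^m$. There is a number $p\ge\exp(-m^C/\gamma_m)$ such that
\[
\bE\,\eN(F)\ge\frac p2\Bigl(\frac nm\Bigr)^m,\qquad
\bP\Bigl(\eN(F)<\frac p4\Bigl(\frac nm\Bigr)^m\Bigr)\le\frac4{np^2}+o(1).
\]
\end{proposition}

\begin{proof}
Put $\rho:=j+1\le m$. By \eqref{eq:gamma}, \eqref{eq:bessel} and \eqref{eq:airy}, $\Lambda(\rho)\le-m^{-C}\gamma_m^{1/2}$. The error $Cm^2/n$ in \eqref{eq:bessel} is negligible in comparison, so $G(\rho)\le-m^{-C}\gamma_m^{1/2}$ as well. Let
\[
T:=m/|G(\rho)|,\qquad p:=\bP(F(x)>T)\ge e^{-T^2}\ge\exp(-m^C/\gamma_m).
\]
The function $F_x:=F-F(x)G(\dist(x,\cdot))$ is independent of $F(x)$. By Lemma \ref{lem:tame}, the probability $q$ that $|F_x|>m$ somewhere on $S(x,\rho)$ is $o(1)$. Suppose that $F(x)>T$ and that $|F_x|\le m$ on $S(x,\rho)$. Then $F<0$ on this sphere, so $x$ lies in a nodal domain of volume at most $\bom_m\rho^m$.

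Let $Y$ be the proportion of $\Sigma$ on which $F>T$. Let $Y'$ be the proportion of points $x$ at which $F(x)>T$ but the bound on $F_x$ fails. Since $\vol\Sigma\ge\bom_mn^m$, we obtain
\[
\eN(F)\ge(Y-Y')(n/m)^m,\qquad\bE Y=p,\qquad\bE Y'=pq .
\]
This gives the first assertion. By (A3), the variance of $Y$ is at most the mean of $|G(\dist(x,\cdot))|$, hence at most $d^{-1/2}\le1/n$. So $\bP(Y<p/2)\le4/(np^2)$, while $\bP(Y'>p/4)\le4q$.
\end{proof}

\subsection{Conclusion}\label{ss:end}
To prove Theorem \ref{th:1}, let $n\to\infty$ in Propositions \ref{prop:upper} and \ref{prop:lower}. The expansion \eqref{eq:loglog} follows from \eqref{eq:gammaasy}.

Under the hypothesis of Theorem \ref{th:2}(b), with $C$ large, we have $p\ge n^{-1/4}$ and $4m^m\le n^{1/2}$. The conclusion then follows from Proposition \ref{prop:lower}.

We turn to Theorem \ref{th:2}(a). Since $F$ has mean zero, $\eN(F)\ge2$. The case $n=1$ is trivial. For $n\ge m^{10}$, Proposition \ref{prop:upper} gives
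\[
\bP(\eN(F)>2)\le\exp\bigl(m\log n-m^{-C}/\gamma_m\bigr),
\]
which tends to $0$ when $\log n\le m^{-C-2}/\gamma_m$.

Finally, let $2\le n\le m^{10}$. Then $\Sigma$ has diameter at most $m^{11}$. By Lemma \ref{lem:tame}, with probability $1-o(1)$ both $F$ and $-F$ are tame on all of $\Sigma$. Wherever $F\le0$, the Hessian $(\nabla^2F)^\circ-\frac FmI$ then has at least two positive eigenvalues. By (A5), the set $\{F>0\}$ is connected. The same applies to $-F$.\qed

\section{The proof of Theorem \ref{th:3}}\label{s:4}

Since $b(m)$ does not depend on the manifold, we work on a flat torus. Dilate distances by $\sqrt L$ and normalize the variance. Then $u_L$ converges locally in law, with its derivatives, to the stationary Gaussian field $\Phi$ on $\bR^m$ whose spectral measure is the uniform probability on the unit ball. Let $\beta(m)$ be the limit of the expected number of nodal domains per unit of dilated volume. By Weyl's law, $b(m)=(2\pi)^m\beta(m)/\bom_m$. So $\log b(m)=\log\beta(m)+O(m\log m)$.

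Put $X:=\nabla^2\Phi(0)$. The moments of the spectral measure show that $\nabla\Phi(0)$ has covariance $I/(m+2)$, and that
\begin{equation}\label{eq:jet}
X^\circ=\sigma A^\circ,\qquad\tr X=-\frac m{m+2}\,\Phi(0)+s\zeta,
\end{equation}
where
\[
\sigma^2=\frac1{(m+2)(m+4)},\qquad s^2=\frac{4m}{m+2}\,\sigma^2 .
\]
Here $\Phi(0)$ and $\zeta$ are standard Gaussian variables, and $\Phi(0),\nabla\Phi(0),\zeta,A^\circ$ are independent.

\subsection{The upper bound}
Let $\mathcal A$ be the event that $\Phi(0)\le0$ and $X$ has at most one positive eigenvalue. By (A5), the Kac--Rice formula \cite[Thm.~6.4]{AW} and the symmetry in the sign,
\[
\beta(m)\le2\Bigl(\frac{m+2}{2\pi}\Bigr)^{m/2}\bE\bigl(|\det X|\,\mathbf 1_{\mathcal A}\bigr)\le m^{Cm}\bigl(\bP(\mathcal A)+e^{-m^3}\bigr).
\]
For the second inequality we split according to whether $|X|\le m^2$.

On $\mathcal A$ we have $\tr X\ge-s|\zeta|$. So all the eigenvalues of $X^\circ$ except the largest are at most $s|\zeta|/m$. As $X^\circ$ has trace zero and $s\le2\sigma$, this gives
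\[
\|A^\circ\|_1\le2|A^\circ|+4|\zeta| .
\]
By \eqref{eq:B2} and the Gaussian tail of $\zeta$, the right-hand side is at most $Cm\sqrt{\log m}$, outside an event of probability $2e^{-m^2\log m}$. Now \eqref{eq:B3} yields
\[
\log\bP(\mathcal A)\le-\tfrac14m^2\log m+Cm^2\log\log m .
\]

\subsection{The lower bound}
Put $\delta:=m^{-8}$ and consider the event $\mathcal E$ given by
\[
\delta\le\Phi(0)\le2\delta,\qquad|\nabla\Phi(0)|\le\delta,\qquad-2m\le\zeta\le-m,\qquad|A^\circ|\le1 .
\]
By independence and \eqref{eq:B4}, $\log\bP(\mathcal E)\ge-\frac14m^2\log m-Cm^2$. On $\mathcal E$, \eqref{eq:jet} gives $\tr X\le-3/2$, and hence $X\le-I/(2m)$.

Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_0$ is the conditional expectation of $\Phi$ given its $2$-jet at $0$. On $\mathcal E$, the square of the Cameron--Martin norm of $\Phi_0$ is
\[
\Phi(0)^2+(m+2)|\nabla\Phi(0)|^2+\zeta^2+\tfrac12|A^\circ|_{HS}^2\le Cm^2 .
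\]
Every derivative of $\Phi$ in unit directions has variance at most $1$. Therefore $|\nabla^3\Phi_0|\le Cm$ everywhere on $\bR^m$. The field $\Phi_1$ is independent of $\mathcal E$. By (A1), with probability at least $1/2$ it satisfies $|\nabla^3\Phi_1|\le m$ on the unit ball.

When both events occur, $\Phi(0)>0$, while on the sphere of radius $\varepsilon:=m^{-3}$ we have
\[
\Phi\le2\delta+\delta\varepsilon-\frac{\varepsilon^2}{4m}+Cm\varepsilon^3<0 .
\]
So the ball of radius $\varepsilon$ contains a nodal domain. These sign conditions are open, hence they pass to the dilated $u_L$ for large $L$. Placing disjoint balls at unit spacing, we get $\beta(m)\ge\bP(\mathcal E)/2$. This completes the proof of Theorem \ref{th:3}.\qed

\appendix

\section{Background results}\label{s:A}

\noindent\textbf{(A1)} \emph{Suprema} \cite[Thms.~1.3.3, 2.1.1]{AT}. Let $(X_t)$ be a continuous centered Gaussian process on a compact set, with variances at most $\sigma^2$. Let $N(\varepsilon)$ be its covering numbers for the $L^2(\bP)$ distance. Then
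\[
\bE\sup|X_t|\le C\sigma+C\int_0^\sigma\sqrt{\log N(\varepsilon)}\,d\varepsilon .
\]
Moreover, $\sup|X_t|$ exceeds its mean by $\tau\sigma$ with probability at most $e^{-\tau^2/2}$.

\smallskip\noindent\textbf{(A2)} \emph{Gaussian isoperimetry} \cite[Ch.~2]{Led}. In a Euclidean space with the standard Gaussian measure, let $\mathcal T$ be a closed set of measure at least $1/20$. For $\tau\ge2$, its $\tau$-neighborhood has measure at least $1-e^{-(\tau-2)^2/2}$. A $1$-Lipschitz function deviates from its mean by $\tau$ with probability at most $2e^{-\tau^2/2}$.

\smallskip\noindent\textbf{(A3)} \emph{Correlations.} If $\xi,\xi'$ are jointly Gaussian standard variables, then the covariance of $\mathbf 1_{\xi>T}$ and $\mathbf 1_{\xi'>T}$ is at most $|\bE\xi\xi'|$. This is immediate from the expansion in Hermite polynomials.

\smallskip\noindent\textbf{(A4)} \emph{Concentration on spheres.} Equip a round $k$-sphere of radius at most $s$, $k\ge2$, with its uniform probability measure. For $p\ge2$, every Lipschitz function $\varphi$ with mean $\bar\varphi$ satisfies
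\[
\|\varphi-\bar\varphi\|_p\le Cs\sqrt{p/k}\;\|\nabla\varphi\|_p .
\]
This is the moment estimate of Aida and Stroock \cite{AS}, applied to the logarithmic Sobolev inequality of the sphere.

\smallskip\noindent\textbf{(A5)} \emph{A Morse inequality.} Let $u$ be a Morse function on a closed connected manifold, with $0$ as a regular value. Let $k$ be the number of critical points at which $u<0$ and the Hessian has exactly one positive eigenvalue. Then $\{u>0\}$ has at most $1+k$ components. Indeed, as $t$ decreases from $0$, components of $\{u>t\}$ can merge only at these points, two at a time, and in the end a single component remains. The Gaussian functions to which we apply this have a nondegenerate $1$-jet at each point, so they satisfy the hypotheses almost surely \cite[Ch.~6]{AW}.

\section{Gaussian symmetric matrices}\label{s:B}

We have $A=A^\circ+\sqrt{2/m}\,\zeta'I$, where $\zeta'$ is a standard Gaussian variable independent of $A^\circ$. The matrix $A^\circ/\sqrt2$ is a standard Gaussian vector for the Hilbert--Schmidt norm. The eigenvalues of $A$ have density
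\[
\frac1{\boldsymbol Z_m}\,e^{-\sum\mu_i^2/4}\prod_{i<k}|\mu_i-\mu_k|,
\]
and Selberg's formula gives $\log\boldsymbol Z_m=\frac14m^2\log m+O(m^2)$; see \cite[\S2.5]{AGZ}.

\begin{lemma}
There is an absolute constant $c_0>0$ such that, for $1\le\rho\le m$,
\begin{align}
\bP\bigl(A^\circ\text{ has fewer than $c_0m$ eigenvalues}\ge\sqrt m\bigr)&\le e^{-cm^2},\label{eq:B1}\\
\bP\bigl(|A^\circ|\ge Cm\sqrt{\log m}\bigr)&\le e^{-m^2\log m},\label{eq:B2}\\
\log\bP\bigl(\|A^\circ\|_1\le\rho m\bigr)&\le-\tfrac14m^2\log m+\tfrac12m^2\log\rho+Cm^2,\label{eq:B3}\\
\log\bP\bigl(|A^\circ|\le1\bigr)&\ge-\tfrac14m^2\log m-Cm^2.\label{eq:B4}
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi(x)=\min((x-1)_+,1)$. The quantity $\tr\varphi(A^\circ/\sqrt m)$ is at most the number of eigenvalues $\ge\sqrt m$. It is a $1$-Lipschitz function of $A^\circ$. By Wigner's semicircle law, its mean is at least $2c_0m$ for some $c_0>0$. So \eqref{eq:B1} follows from (A2). So does \eqref{eq:B2}, since $\bE|A^\circ|\le C\sqrt m$.

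If $\|A^\circ\|_1\le\rho m$ and $|\zeta'|\le1$, then $\sum|\mu_i|\le2\rho m$. This condition defines a region of volume at most $(4\rho m)^m$. On it, the inequality between the geometric and arithmetic means gives
\[
\prod_{i<k}|\mu_i-\mu_k|\le\prod_{i<k}\bigl(|\mu_i|+|\mu_k|\bigr)\le(4\rho)^{m(m-1)/2}.
\]
This proves \eqref{eq:B3}.

Finally, $|A^\circ|\le2|A|$. By Jensen's inequality, the integral of $\prod_{i<k}|\mu_i-\mu_k|$ over $[-\frac12,\frac12]^m$ is at least $e^{-Cm^2}$. This proves \eqref{eq:B4}.
\end{proof}

\end{document}
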